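\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmq}[thm]{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Speh}{\mathrm{Speh}}
\newcommand{\Lang}{\mathrm{Lang}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\nr}{\vert\cdot\vert}
\newcommand{\cS}{\mathcal S}
\newcommand{\fin}{\hfill$\square$\medskip}

\begin{document}

\title{The poles of $L$-functions of pairs for classical groups are simple}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ be a cuspidal representation of a symplectic or special orthogonal group over a number field, and let $\rho$ be a cuspidal representation of $\GL(d)$. We prove that all the poles of the complete function $L(\rho\times\pi,s)$, defined with the local Langlands parameters, are simple. There is no hypothesis on the Arthur parameter of $\pi$ or on the archimedean components, and the group need not be quasi-split.

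M{\oe}glin related the poles of $L(\rho\times\pi,s)/L(\rho\times\pi,s+1)$ to Eisenstein series, under a regularity hypothesis at infinity and with a condition on the residue. We remove the hypothesis and replace $s+1$ by $s+c$ for any integer $c\geq1$. For large $c$ the condition on the residue disappears, and the order of the $L$-function itself is given by that of a single intertwining operator.
\end{abstract}

\tableofcontents

\section{Notations}\label{notations}

Let $k$ be a number field, $V$ a symplectic or quadratic space over $k$ of dimension at least $2$, and $G=Sp(V)$ or $SO(V)$. We exclude the split torus $SO(1,1)$. Let $m^*$ be the dimension of the standard representation of the $L$-group of $G$. Put $r_G=\mathrm{Sym}^2$ if $\dim V$ is odd, and $r_G=\wedge^2$ otherwise.

We fix an irreducible square-integrable automorphic representation $\pi$ of $G$ and a unitary cuspidal representation $\rho$ of $\GL(d)$. After a translation in $s$, we may and do assume that the central character of $\rho$ is trivial on $\mathbb R_{>0}$, embedded diagonally at infinity. Normalized parabolic induction is written $\times$ and $\rtimes$.

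Let $A(s)$ be a meromorphic function, or a meromorphic family of operators on $K$-finite vectors. Then $\ord_{s_0}A$ is the largest integer $n$ such that $(s-s_0)^{-n}A(s)$ is holomorphic at $s_0$, and the value of this expression at $s_0$ is the \emph{leading coefficient}. Poles thus have negative order. We write $f\sim g$ if $f/g$ is entire and has no zero.

Let $F$ be a local field of characteristic $0$. An irreducible representation of $G(F)$, denoted for the moment by $\pi$, is the Langlands quotient of some
$$\sigma_1\nr^{x_1}\times\cdots\times\sigma_l\nr^{x_l}\rtimes\pi_{temp},\qquad x_1>\cdots>x_l>0,$$
with $\sigma_i$ and $\pi_{temp}$ tempered. Put $e(\pi)=x_1$, or $e(\pi)=0$ if $l=0$. A unitary generic representation $\tau$ of $\GL(d,F)$, such as a local component of $\rho$, has the form $\times_a\,\delta_a\nr^{y_a}$, with $\delta_a$ in the unitary discrete series and $-1/2<y_a<1/2$. The local factor of the pair is
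\begin{equation}\label{defL}
L(\tau\times\pi,s)=L(\tau\times\pi_{temp}^{\GL},s)\prod_{i=1}^l L(\tau\times\sigma_i,s+x_i)\,L(\tau\times\sigma_i^\vee,s-x_i).
\end{equation}
Here $\pi_{temp}^{\GL}$ is the tempered representation given by the local Langlands correspondence \cite{A2,CZ1,I}. Local factors have no zero, and the factor of a pair of tempered representations has no pole in $\re s>0$. Hence only the factors $L(\tau\times\sigma_i^\vee,s-x_i)$ can have a pole in $\re s\geq1/2$. The global function $L(\rho\times\pi,s)$ is the product of the local factors over \emph{all} places. It is meromorphic \cite{La}.

For $c\geq1$, let $\Speh(\rho,c)$ be the discrete representation of $\GL(cd)$ attached to $\rho$ in \cite{MW1}, and put
$$\Delta_c(\rho,s)=\Speh(\rho,c)\nr^{s+(c-1)/2}.$$
It is a quotient of $\rho\nr^{s+c-1}\times\cdots\times\rho\nr^{s}$. Its local components are the irreducible representations
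$$\Delta_c(\tau,s)=\times_a\,\Speh(\delta_a,c)\nr^{s+y_a+(c-1)/2},$$
whose Langlands data are the $\delta_a\nr^{s+y_a+j}$ with $0\leq j<c$. If $\re s_0\geq1/2$, these exponents have positive real part at $s=s_0$. Adding these data to those of a local representation $\pi$ then defines the \emph{Langlands subquotient} $\Lang_c(\tau,\pi,s_0)$ of $\Delta_c(\tau,s_0)\rtimes\pi$.

Finally, $H_c$ is the group obtained from $G$ by adding $cd$ hyperbolic planes to $V$, and $P_c$ is its parabolic subgroup with Levi factor $\GL(cd)\times G$. To $I_c(s)=\Delta_c(\rho,s)\rtimes\pi$ are attached the Eisenstein series $E_c(s,f)$ and the global standard intertwining operator $M_c(s)$.

\section{Introduction}\label{introduction}

The endoscopic classification attaches to $\pi$ a representation
$$\pi^{\GL}=\times_{(\rho',b')\in\cS}\Speh(\rho',b')$$
of $\GL(m^*)$. Let $\cS_\rho$ be the set of integers $b$ with $(\rho,b)\in\cS$. The Rankin--Selberg function $L(\rho\times\pi^{\GL},s)$ differs from $L(\rho\times\pi,s)$ at finitely many places, and its poles are easy to list. Unless central values vanish, it has multiple poles as soon as $\cS_\rho$ contains an integer $b\geq2$, and their order can be as large as $2|\cS_\rho|$.

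M{\oe}glin showed in \cite{M} that $L(\rho\times\pi,s)$ has fewer poles. She assumes that $\pi$ is cohomological at infinity and that, for some $s_1>0$, the representations $\rho_v\nr^{s_1}\rtimes\pi_v$ have regular integral infinitesimal character at all archimedean places. For real $s_0\geq s_1$ she proves that the order of $L(\rho\times\pi,s)$ at $s_0$ is at least that of $L(\rho\times\pi^{\GL},s)$ (\cite[4.5]{M}). For cuspidal $\pi$ and $s_0>1/2$, she also proves that $L(\rho\times\pi,s)/L(\rho\times\pi,s+1)$ has at most a simple pole at $s_0$. The pole occurs exactly when $E_1$ has a pole whose residue is the tensor product of the Langlands subquotients (\cite[5.1]{M}).

These results leave room for multiple poles of $L(\rho\times\pi,s)$, since the poles of the quotient at different points $(b+1)/2$ could add up. We show that this never happens (Theorem \ref{simple}):

\medskip\noindent
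{\sl If $\pi$ is cuspidal, every pole of $L(\rho\times\pi,s)$ in $\mathbb C$ is simple. The poles lie among the points $(1\pm b)/2$, where $1\leq b\leq\max\cS_\rho$ and $b\equiv\max\cS_\rho \pmod 2$.}
\medskip

This comes from an extension of M{\oe}glin's theorem on Eisenstein series. Put
$$\Lambda(s)=L(\rho,r_G,2s)\,L(\rho\times\pi,s),\qquad \Lambda_c(s)=\frac{\Lambda(s)}{L(\rho\times\pi,s+c)}.$$
The factor $L(\rho,r_G,2s)$ has neither zero nor pole in $\re s>1/2$. With no hypothesis at infinity, we prove (Theorem \ref{eisenstein}):

\medskip\noindent
{\sl Let $\pi$ be cuspidal, $c\geq1$ and $\re s_0\geq1/2$. Then $\Lambda_c$ has at most a simple pole at $s_0$. It has one if and only if $M_c$ has a pole at $s_0$ and the image of the residue has the tensor product of the Langlands subquotients as a subquotient. If $c>m^*$, the last condition is automatic, and $\ord_{s_0}\Lambda=\ord_{s_0}M_c$.}
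\medskip

For $c=1$, the example proposed in \cite[5.3]{M} indicates that the condition on the residue cannot be dropped. For $c>m^*$ we get a necessary and sufficient condition for a pole of the $L$-function, and we determine all the poles of $E_c$ in $\re s\geq1/2$.

The proof has a local part and a global part. Locally, for any irreducible representation of $G(F)$, the factor \eqref{defL} has the same order as the intertwining operator attached to a long Speh representation (Proposition \ref{long}). Globally, the series $E_c$ have only simple poles in $\re s\geq1/2$ (Proposition \ref{simpleE}). These two steps use the classification only to define the local factors. We use it further to locate the poles and to reach the left half-plane. The local result also shows that, for quasi-split $G$ and any square-integrable $\pi$, the quotient $L(\rho\times\pi,s)/L(\rho\times\pi^{\GL},s)$ is entire, again with no hypothesis at infinity (Theorem \ref{comparison}).

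For $d=1$, the simplicity of the poles was obtained by the doubling method, by Kudla and Rallis \cite{KR} for partial $L$-functions and by Yamana \cite{Y} for complete ones. When all the $b'$ equal $1$, it reduces to the theory of pairs for linear groups \cite{JS,MW1}. For split groups and any $d$, Cai, Friedberg and Kaplan \cite{CFK1,CFK2} construct the complete function by generalized doubling, prove its functional equation, and show that suitably ramified twists are entire. Eisenstein series induced from a Speh representation and a generic cuspidal representation are studied by Jiang, Liu and Zhang \cite{JLZ}. We do not know an earlier proof of the simplicity for $d>1$ and arbitrary $\pi$.

Several of our arguments are borrowed. Proposition \ref{defect} adapts the diagram of \cite[4.1]{M}, and the location of the poles follows \cite[\S6]{M}. Lemma \ref{linear} is a case of the results of \cite[Part I]{MW1}. Proposition \ref{simpleE} is a variant of Langlands' self-adjointness argument for cuspidal Eisenstein series. The use of standard characters in \ref{comp} goes back to \cite{A2}, and is related to the closure ordering studied in \cite{HLLZ}.

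Some points of \cite{M} are not extended here. We do not prove that the residue of $E_1$ is irreducible. We do not compare the two quotients $L(s)/L(s+1)$ attached to $\pi$ and $\pi^{\GL}$. We obtain the functional equation only up to an invertible entire function, which is all we need.

\section{The functional equation}\label{functional}

\subsection{Results taken from the classification}\label{facts}

We use two facts. For quasi-split groups they are in \cite[Theorem 1.5.2, Proposition 2.3.1]{A2}, completed by \cite{AGIKMS,HD}. For the other orthogonal groups, see \cite{I}, \cite{CZ1} and \cite[Theorem 2.1]{CZ2}. At archimedean places, (F2) is in \cite[\S3]{A1}.

\medskip\noindent
(F1) There is a finite set $\cS$ of distinct pairs $(\rho',b')$, with $\rho'$ cuspidal and self-dual, such that $\pi^{\GL}=\times_{\cS}\Speh(\rho',b')$ has the Satake parameters of $\pi$ at almost all places. Moreover, $b'$ is even if and only if $L(\rho',r_G,s)$ has a pole at $1$.

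\medskip\noindent
(F2) At each place $v$, put
$$r_v(\rho,s)=\frac{L(\rho_v\times\pi_v,s)\,L(\rho_v,r_G,2s)}{L(\rho_v\times\pi_v,s+1)\,L(\rho_v,r_G,2s+1)}.$$
The standard operator on $\rho_v\nr^s\rtimes\pi_v$, followed by the standard operator in the opposite direction, is a scalar $\sim r_v(\rho,s)\,r_v(\rho^\vee,-s)$.

\subsection{A periodicity argument}

\begin{prop}\label{fe}
We have $L(\rho\times\pi,s)\sim L(\rho^\vee\times\pi,1-s)$.
\end{prop}

Let $g(s)=L(\rho\times\pi,s)/L(\rho^\vee\times\pi,1-s)$ and $D(s_0)=\ord_{s_0}g$. Let $r(\rho,s)$ be the product of the $r_v(\rho,s)$, continued meromorphically. Apply the functional equation of the global operator $M_1(s)$ to a section which is spherical outside a finite set of places. The Gindikin--Karpelevich formula and (F2) give $r(\rho,s)\,r(\rho^\vee,-s)\sim1$. The factors involving $r_G$ cancel, because $L(\rho,r_G,z)\sim L(\rho^\vee,r_G,1-z)$ by \cite{S2,He}. What remains is $g(s)\sim g(s+1)$. So $D$ has period $1$.

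Put $q(\rho,s)=L(\rho\times\pi,s)/L(\rho\times\pi^{\GL},s)$. By (F1) it is a finite product of quotients of local factors. The functional equation for linear groups gives
$$g(s)\sim q(\rho,s)/q(\rho^\vee,1-s).$$
The poles of the $p$-adic factors lie in a vertical strip. Up to invertible functions, the archimedean part of $L(\rho\times\pi,s)$ is a product of factors $\Gamma((s+\mu)/2)$. Passing to $\rho^\vee$ replaces the classes $\mu$ modulo $\mathbb Z$ by their opposites. The same holds for $\pi^{\GL}$.

Fix $s_0$. Let $a$ be the number of factors with $s_0+\mu\in\mathbb Z$ for $\pi$, and let $a'$ be this number for $\pi^{\GL}$. For a large integer $n$, each such factor has a simple pole at exactly one of $s_0-n$ and $s_0-n-1$. Therefore
$$D(s_0-n)+D(s_0-n-1)=a'-a.$$
Far to the right only $q(\rho^\vee,1-s)$ contributes, and the same count gives
$$D(s_0+n)+D(s_0+n+1)=a-a'.$$
Both left-hand sides equal $2D(s_0)$. Hence $D(s_0)=0$. \fin

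\section{Poles of local factors and of $L$-functions}\label{local}

Until \ref{comp}, all representations are over a local field $F$ of characteristic $0$, archimedean or not. The space $V$ is arbitrary, $\pi$ is any irreducible representation of $G(F)$, and $\tau$ is unitary generic.

For parabolic subgroups $R,R'$ with the same Levi factor, $J_{R'|R}$ denotes the standard intertwining operator. We use the following standard properties (\cite[\S\S1--2]{A1}, \cite[IV and XI]{BW}, \cite[IV]{W}).
\begin{itemize}
\item $J_{R'|R}$ is compatible with induction in stages and with subquotients of the inducing representation. In particular, its order can only increase on passing to a subquotient.
\item $J_{R''|R}=J_{R''|R'}J_{R'|R}$ if no wall is crossed twice. For irreducible inducing data, $J_{R|R'}J_{R'|R}$ is the product of the scalars attached to the walls crossed.
\item For essentially tempered data, $J_{R'|R}$ is holomorphic and nonzero wherever the exponent has positive real part on all the roots crossed.
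\item The Langlands quotient has multiplicity one in its standard module. It is the unique irreducible submodule of the module induced from the opposite parabolic subgroup.
\end{itemize}

\subsection{General linear groups}\label{lin}

Let $\sigma,\sigma'$ be irreducible representations of linear groups. Let $J(\sigma,\sigma',z)$ be the standard operator on $\sigma\nr^z\times\sigma'$, and put
$$r(\sigma,\sigma',z)=L(\sigma\times\sigma'^\vee,z)/L(\sigma\times\sigma'^\vee,z+1).$$
The composite of $J(\sigma,\sigma',z)$ with the opposite operator is $\sim r(\sigma,\sigma',z)\,r(\sigma',\sigma,-z)$. If $\sigma$ and $\sigma'$ are unitary, $r(\sigma,\sigma',z)^{-1}J(\sigma,\sigma',z)$ is holomorphic and bijective on $\re z=0$. See \cite{S1}, \cite[Theorem 2.1]{A1} and \cite[I.1]{MW1}.

\begin{lem}\label{linear}
Let $\delta$ be in the unitary discrete series, let $\sigma$ be tempered, and let $\re z_0\geq0$. Then
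$$\ord_{z_0}J(\Speh(\delta,c),\sigma,z)\ \geq\ \ord_{z_0}L\bigl(\delta\times\sigma^\vee,z-\tfrac{c-1}2\bigr).$$
\end{lem}

The right-hand side is at most $0$, so there is nothing to prove if the operator is holomorphic. It is holomorphic if $\re z_0>(c-1)/2$, by positivity of the exponents. It is also holomorphic if $2\re z_0\notin\mathbb Z$. Indeed, $\Speh(\delta,c)$ and $\sigma$ embed in representations induced from supercuspidal representations (characters, if $F$ is archimedean) whose exponents have real part in $\frac12\mathbb Z$. A rank one operator has a pole only where the difference of the two exponents has real part in $\frac12\mathbb Z$.

There remains the case where $t=2\re z_0$ is an integer with $0\leq t<c$. The representation $\Speh(\delta,c)\nr^z$ is a quotient of
$$\delta\nr^{z+\frac{c-1}2}\times\cdots\times\delta\nr^{z+\frac{c+1}2-t}\times\Speh(\delta,c-t)\nr^{z-\frac t2}.$$
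At $z_0$, the first $t$ factors have exponents of positive real part, so their operators with $\sigma$ are holomorphic. The last factor is unitary at $z_0$. Its operator with $\sigma$ therefore has the order of
$$L\bigl(\delta\times\sigma^\vee,z-\tfrac{c-1}2\bigr)\big/L\bigl(\delta\times\sigma^\vee,z+\tfrac{c+1}2-t\bigr),$$
and the denominator has order $0$. \fin

\subsection{Local factors and the Langlands subquotient}\label{locdef}

Let $J_c(\tau,\pi,s)$ be the operator $J_{\bar P_c|P_c}$ on $\Delta_c(\tau,s)\rtimes\pi$. For $\re s_0\geq1/2$, define
$$\df_c(\tau,\pi,s_0)=\ord_{s_0}\frac{L(\tau\times\pi,s)}{L(\tau\times\pi,s+c)}-\ord_{s_0}J_c(\tau,\pi,s).$$

\begin{prop}\label{defect}
We have $\df_c(\tau,\pi,s_0)\geq0$. Equality holds if and only if $\Lang_c(\tau,\pi,s_0)$ is a subquotient of the image of the leading coefficient of $J_c(\tau,\pi,s)$ at $s_0$.
\end{prop}

Abbreviate $\Lang=\Lang_c(\tau,\pi,s_0)$. Write $\Delta_c(\tau,s)$ as the Langlands quotient of $\tau_1\nr^{s+u_1}\times\cdots\times\tau_n\nr^{s+u_n}$, with $\tau_j$ tempered and $u_1>\cdots>u_n>-1/2$. Put
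$$\Sigma_s=\tau_1\nr^{s+u_1}\otimes\cdots\otimes\tau_n\nr^{s+u_n}\otimes\sigma_1\nr^{x_1}\otimes\cdots\otimes\sigma_l\nr^{x_l}\otimes\pi_{temp}.$$
Let $R\subset P_c$ be the parabolic subgroup corresponding to this order of the factors. The operator $J_{\bar R|R}$ on $I_R(\Sigma_s)$ is the composite of a surjection onto $\Delta_c(\tau,s)\rtimes\pi$, of $J_c(\tau,\pi,s)$, and of an injection. The surjection and the injection come from the Langlands operator of the Levi factor of $P_c$, and do not depend on $s$. So we may replace $J_c(\tau,\pi,s)$ by $J_{\bar R|R}$.

Put $r_{ji}(s)=r(\tau_j,\sigma_i,s+u_j-x_i)$ and $t_{ji}=\re s_0+u_j-x_i$. The quotient $L(\tau\times\pi,s)/L(\tau\times\pi,s+c)$ is the telescoping product of the $L(\tau_j\times\pi,s+u_j)/L(\tau_j\times\pi,s+u_j+1)$. By \eqref{defL},
\begin{equation}\label{ordl}
\ord_{s_0}\frac{L(\tau\times\pi,s)}{L(\tau\times\pi,s+c)}=\sum_{t_{ji}\leq0}\ord_{s_0}r_{ji}.
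\end{equation}

Let $R'$ be obtained by ordering the linear factors by decreasing real part of their exponents at $s_0$, with $\tau_j$ before $\sigma_i$ if $t_{ji}=0$. All these real parts are positive, and a product of two tempered representations of linear groups is irreducible. Hence $I_{R'}(\Sigma_{s_0})$ is the standard module of $\Lang$.

The walls between $R$ and $R'$ correspond to the pairs with $t_{ji}<0$. It follows that $A=J_{R|R'}$ and $B=J_{\bar R'|\bar R}$ are holomorphic and nonzero at $s_0$. We have $J_{\bar R|R}=J_{\bar R|R'}J_{R'|R}$ and $J_{\bar R'|R'}=B\,J_{\bar R|R'}$. Therefore
\begin{equation}\label{diagram}
B\,J_{\bar R|R}\,A=\mu\,J_{\bar R'|R'},\qquad\text{where }\mu=J_{R'|R}J_{R|R'}.
\end{equation}
By \ref{lin}, the scalar $\mu$ has order $\sum_{t_{ji}<0}\ord_{s_0}r_{ji}$, since the factors $r(\sigma_i,\tau_j,x_i-u_j-s)$ have order $0$ for these pairs.

Next, $J_{\bar R'|R'}$ first exchanges the pairs with $t_{ji}=0$, and then applies an operator which is holomorphic at $s_0$ and equals there the Langlands operator. By \ref{lin}, each exchange is $r_{ji}$ times an operator which is holomorphic and bijective at $s_0$. Thus $J_{\bar R'|R'}$ has order $\sum_{t_{ji}=0}\ord_{s_0}r_{ji}$, and its leading coefficient has image $\Lang$.

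So the operator \eqref{diagram} has the order \eqref{ordl}, and its leading coefficient has image $\Lang$. Since $A$ and $B$ are holomorphic, $\df_c\geq0$. If $J^*$ is the leading coefficient of $J_{\bar R|R}$, then $\df_c=0$ if and only if $B(s_0)J^*A(s_0)\neq0$. In that case this composite has image $\Lang$, and so $\Lang$ is a subquotient of the image of $J^*$.

Conversely, suppose that $\Lang$ is a subquotient of the image of $J^*$. It is a quotient of the image of $A(s_0)$, and a submodule of the image of $B(s_0)$, because these operators are nonzero. It has multiplicity one in all the modules involved, so it does not occur in the kernel of any of the three operators. Their composite is therefore nonzero. \fin

\subsection{Long Speh representations}\label{loclong}

\begin{lem}\label{mult}
Suppose that $\pi$ is a subquotient of $\sigma_1\nr^{x_1}\times\cdots\times\sigma_l\nr^{x_l}\rtimes\pi_0$, where the $\sigma_i$ are tempered, the $x_i$ are any real numbers, and $\pi_0$ is irreducible. If $\re s_0+(c-1)/2\geq1/2+|x_i|$ for all $i$, then
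$$\ord_{s_0}J_c(\tau,\pi,s)\geq\ord_{s_0}J_c(\tau,\pi_0,s)+\sum_i\ord_{s_0}L(\tau\times\sigma_i,s+x_i)L(\tau\times\sigma_i^\vee,s-x_i).$$
\end{lem}

We may replace $\pi$ by the full induced representation. The operator is then a product of three kinds of operators. It moves $\Delta_c(\tau,s)$ past each $\sigma_i\nr^{x_i}$, applies $J_c(\tau,\pi_0,s)$, and moves $\Delta_c(\tau,s)$ past each $\sigma_i^\vee\nr^{-x_i}$. The steps in linear groups are products of the operators
$$J\bigl(\Speh(\delta_a,c),\sigma_i,s+y_a+\tfrac{c-1}2-x_i\bigr),\quad J\bigl(\Speh(\delta_a,c),\sigma_i^\vee,s+y_a+\tfrac{c-1}2+x_i\bigr).$$
Their arguments have nonnegative real part at $s_0$. Apply Lemma \ref{linear} and sum over $a$ and $i$. \fin

\begin{prop}\label{long}
If $\re s_0\geq1/2$ and $\re s_0+(c-1)/2\geq e(\pi)+1/2$, then $\df_c(\tau,\pi,s_0)=0$ and
$$\ord_{s_0}L(\tau\times\pi,s)=\ord_{s_0}J_c(\tau,\pi,s).$$
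\end{prop}

The factor $L(\tau\times\pi,s+c)$ has order $0$ at $s_0$. So Proposition \ref{defect} gives $\ord J_c(\tau,\pi,s)\leq\ord L(\tau\times\pi,s)$. For the opposite inequality, apply Lemma \ref{mult} to the standard module of $\pi$. The operator $J_c(\tau,\pi_{temp},s)$ is holomorphic at $s_0$, because the Langlands data of $\Delta_c(\tau,s_0)$ have positive exponents. The factor $L(\tau\times\pi_{temp}^{\GL},s)$ has order $0$. The result follows from \eqref{defL}. \fin

\begin{cor}\label{monotone}
Let $\pi$ be a subquotient of $\sigma_1\nr^{x_1}\times\cdots\times\sigma_l\nr^{x_l}\rtimes\pi_0$, as in Lemma \ref{mult}. Then the function
$$\frac{L(\tau\times\pi,s)}{L(\tau\times\pi_0,s)\prod_iL(\tau\times\sigma_i,s+x_i)L(\tau\times\sigma_i^\vee,s-x_i)}$$
is holomorphic in $\re s\geq1/2$.
\end{cor}

Take $c$ large in Lemma \ref{mult}, and apply Proposition \ref{long} to $\pi$ and to $\pi_0$. \fin

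We also need the classical analogue for $\GL(N,F)$. Write $\Pi'\prec\Pi$ if $\Pi'$ is an irreducible subquotient of the standard module of $\Pi$. Then
\begin{equation}\label{glmono}
L(\tau\times\Pi',s)/L(\tau\times\Pi,s)\quad\text{is entire.}
\end{equation}
To deduce this from the corollary, take $t$ large and consider the representation of $Sp(2N,F)$ whose Langlands data are those of $\Pi'^\vee\nr^t$. It is a subquotient of the representation induced from the Langlands data of $\Pi^\vee\nr^t$. The corollary gives holomorphy of \eqref{glmono} in $\re s\geq1/2-t$.

\subsection{Comparison of the two $L$-functions}\label{comp}

We return to the global situation. This subsection is not used in the sequel.

\begin{thm}\label{comparison}
If $G$ is quasi-split and $\pi$ is square-integrable, the function $L(\rho\times\pi,s)/L(\rho\times\pi^{\GL},s)$ is entire.
\end{thm}

By Proposition \ref{fe} and the functional equation for linear groups, it suffices to show that each local quotient is holomorphic in $\re s\geq1/2$. For even orthogonal groups we work up to outer conjugation, which does not affect the local factors.

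By \cite[Theorem 1.5.2]{A2}, $\pi_v$ is a subquotient of some $\sigma\rtimes\pi_0$. Here $\sigma$ is a product of twisted Speh representations, and $\pi_0$ belongs to the packet of a bounded Arthur parameter $\psi$. If $\pi_\psi$ is the representation of a linear group attached to $\psi$, the parameter of $\pi_v^{\GL}$ is the sum of those of $\sigma$, $\sigma^\vee$ and $\pi_\psi$. By Corollary \ref{monotone}, it is enough to compare $\pi_0$ with $\pi_\psi$.

We recall how the packet is defined (\cite[Theorem 2.2.1 and Lemma 2.2.3]{A2}). The twisted character of $\pi_\psi$ is expanded in twisted standard characters, by inverting a unitriangular matrix of multiplicities. So the only parameters which occur are those of representations joined to $\pi_\psi$ by a chain of relations $\prec$. The stable character of $\psi$ is the corresponding combination of stable standard characters. The same applies to the two summands in a decomposition $\psi=\psi_1\oplus\psi_2$ attached to an endoscopic group. Endoscopic transfer takes a stable standard character to a combination of standard characters with the same parameter.

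Now apply Fourier inversion on the component group to the character identities. The sum of the members of the packet which have the same character of that group as $\pi_0$ is a combination of standard characters. Their parameters have the form $\phi=\phi_1\oplus\phi_2$, with $\phi_j$ joined to $\pi_{\psi_j}$ by a chain of relations $\prec$. There is no cancellation in this sum of members, so $\pi_0$ is a subquotient of one of these standard modules. By Corollary \ref{monotone}, $L(\rho_v\times\pi_0,s)/L(\rho_v\times\phi,s)$ is holomorphic in $\re s\geq1/2$. By \eqref{glmono}, $L(\rho_v\times\phi,s)/L(\rho_v\times\pi_\psi,s)$ is entire. \fin

\section{Applications to Eisenstein series}\label{eis}

In this section $\pi$ is cuspidal and $\re s_0\geq1/2$. Sections $f_s$ of $I_c(s)$ are $K$-finite, and their restriction to $K$ is independent of $s$.

\subsection{Constant terms}\label{constant}

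Let $Q\subset P_c$ be the standard parabolic subgroup of $H_c$ with Levi factor $\GL(d)^c\times G$. By our hypothesis on $V$, it is associate to no other standard parabolic subgroup. Its relative Weyl group is the group of signed permutations of $e_1,\dots,e_c$. The constant term $f_{s,Q}$ lies in the representation induced from
$$\rho\nr^{s}\otimes\rho\nr^{s+1}\otimes\cdots\otimes\rho\nr^{s+c-1}\otimes\pi,$$
and $f_s$ has no other cuspidal component \cite{MW1}. Put $\lambda(s)=(s,s+1,\dots,s+c-1)$. By the formula for the constant terms of an Eisenstein series induced from an arbitrary automorphic form (see \cite{BL}), the only cuspidal component of $E_c(s,f)$ is
\begin{equation}\label{ct}
E_c(s,f)_Q=\sum_{w\in W_c}M(w,\lambda(s))f_{s,Q}.
\end{equation}
Here $W_c$ is the set of signed permutations $w$ with $w(e_j-e_{j+1})>0$ for $1\leq j<c$.

For $w\in W_c$, there is an integer $i=i(w)\in[0,c]$ such that $w$ keeps the signs of the first $i$ coordinates and changes the others. We have $w=w'w_i$, where $w_i\in W_c$ is defined by
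$$w_i\lambda(s)=\bigl(s,\dots,s+i-1,\,-(s+c-1),\dots,-(s+i)\bigr),$$
and $w'$ shuffles the first $i$ entries with the others. Note that $i(w)=0$ only for $w=w_0$, and $i(w)=c$ only for $w=1$.

\begin{lem}\label{terms}
The term of index $w\neq1$ in \eqref{ct} has at $s_0$ a pole of order at most that of $M_{c-i}(s+i)$, where $i=i(w)$. The series $E_c$ has a pole at $s_0$ if and only if one of the operators $M_{c-i}(s+i)$, $0\leq i<c$, has one. If $E_c$ has at most a simple pole at $s_0$, so does $M_c$.
\end{lem}

The operator $M(w',w_i\lambda(s))$ is a product of operators for $\GL(2d)$, each attached to a pair $\rho\nr^{z}\otimes\rho^\vee\nr^{z'}$ with $\re(z-z')\geq2$ at $s_0$. These are holomorphic. Indeed, the Euler products which occur converge absolutely \cite{JS}, and the local integrals converge because $|y_a|<1/2$.

The constant term along the parabolic subgroup of type $(id,(c-i)d)$ of $\GL(cd)$ maps $\Delta_c(\rho,s)$ onto $\Delta_i(\rho,s)\otimes\Delta_{c-i}(\rho,s+i)$. It embeds $I_c(s)$ in the representation induced from the representation $\Delta_i(\rho,s)\otimes I_{c-i}(s+i)$ of $\GL(id)\times H_{c-i}$. Evaluation at the identity maps $I_c(s)$ onto this inducing representation, since it amounts to restricting sections to a closed orbit. On the inducing representation, $M(w_i,\lambda(s))$ acts as $M_{c-i}(s+i)$, followed by the injective map given by the constant term. So, as $f$ varies, the term of index $w_i$ has exactly the order of $M_{c-i}(s+i)$. The first assertion follows.

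The real parts of the entries of $\lambda(s_0)$ are positive and distinct. Hence the exponents $w\lambda(s_0)$ are distinct, and the poles of different terms of \eqref{ct} cannot cancel. Finally, the Laurent coefficients of $E_c(s,f)$ are automorphic forms, and an automorphic form vanishes if all its cuspidal components do \cite[I.3]{MW2}. This gives the other assertions. \fin

\subsection{The poles of the Eisenstein series are simple}

\begin{prop}\label{simpleE}
For every $c\geq1$, $E_c$ and $M_c$ have at most simple poles in $\re s\geq1/2$.
\end{prop}

We argue by induction on $c$. By Lemma \ref{terms}, it suffices to treat $E_c$. Suppose that
$$E_c(s,f)=(s-s_0)^{-m}\Phi+(s-s_0)^{-m+1}\Phi'+\cdots,\qquad m\geq2,\quad\Phi\neq0.$$
In \eqref{ct}, the term of index $1$ is holomorphic. The terms with $0<i(w)<c$ have at most simple poles, by induction. Put $t_j=\re s_0+j-1$, so that $0<t_1<\cdots<t_c$. The only cuspidal exponent of $\Phi$ then has real part
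$$\nu=(-t_c,\dots,-t_1).$$
The cuspidal exponents of $\Phi'$ have real parts $\nu'=\re w\lambda(s_0)$ with $w\in W_c$ and $w\neq1$. In such a $\nu'$, the entry $t_c$ carries a minus sign. So for each $j\in[1,c]$, the sum of the first $j$ entries of $\nu'$ is strictly less than $t_c+\cdots+t_{c-j+1}$. In other words, all the partial sums of $\nu+\nu'$ are negative. Thus $\nu+\nu'$ is a combination of the simple roots of $Q$ with strictly negative coefficients. The same is true of $2\nu$.

We now use the bound of \cite[I.4.1]{MW2}. On a Siegel set, an automorphic form whose cuspidal components all lie along $Q$ is bounded by $\delta_Q^{1/2}$ times the sum of the absolute values of its exponents, up to logarithms. The bound decreases rapidly in the directions of the derived group of the Levi factor. It follows that $|\Phi|^2$ and $\Phi'\overline\Phi$ are integrable on $H_c(k)\backslash H_c(\mathbb A)$. This remains true if $\Phi'$ is replaced by a right translate under an element of a $p$-adic component.

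Choose a finite place $v$, with residue field of order $q$, where $H_c$ is split and $f$ is spherical. An element $h$ of the spherical Hecke algebra at $v$ acts on $E_c(s,f)$ by a holomorphic scalar $\hat h(s)$. Therefore
$$h\Phi=\hat h(s_0)\Phi,\qquad h\Phi'=\hat h(s_0)\Phi'+\frac{d\hat h}{ds}(s_0)\,\Phi.$$
The form $\Phi$ is square-integrable and is an eigenvector of the adjoint $h^*$. So $h^*\Phi=\overline{\hat h(s_0)}\,\Phi$. By the integrability just proved, $\langle h\Phi',\Phi\rangle=\langle\Phi',h^*\Phi\rangle$. Hence
$$\frac{d\hat h}{ds}(s_0)\,\|\Phi\|^2=0\qquad\text{for all }h.$$

Let $\beta_1,\dots,\beta_{cd}$ be the Satake eigenvalues of $\Delta_c(\rho_v,s_0)$. Take for $\hat h$ the trace of the $n$-th power of the Satake parameter in the standard representation. We obtain $\sum_j(\beta_j^n-\beta_j^{-n})=0$ for all $n\geq1$. So the multiset of the $\beta_j$ is stable under inversion, and $|\prod_j\beta_j|=1$. But
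$$\Bigl|\prod_j\beta_j\Bigr|=q^{-cd(\re s_0+(c-1)/2)}<1.$$
This is a contradiction. \fin

\subsection{Poles of $L$-functions and residues}\label{residues}

Recall that $\Lambda(s)=L(\rho,r_G,2s)L(\rho\times\pi,s)$ and $\Lambda_c(s)=\Lambda(s)/L(\rho\times\pi,s+c)$.

\begin{thm}\label{eisenstein}
Let $\pi$ be cuspidal, $c\geq1$ and $\re s_0\geq1/2$.

(i) The function $\Lambda_c$ has at most a simple pole at $s_0$. It has a pole there if and only if $M_c$ has a pole at $s_0$ and $\otimes'_v\Lang_c(\rho_v,\pi_v,s_0)$ is a subquotient of the image of its residue. In that case $E_c$ has a pole at $s_0$.

(ii) Suppose that $c>m^*$. Then $\ord_{s_0}\Lambda=\ord_{s_0}\Lambda_c=\ord_{s_0}M_c$. The series $E_c$ has a pole at $s_0$ if and only if $\Lambda$ has a pole at $s_0+i$ for some integer $i\geq0$.
\end{thm}

Let $S$ be a finite set of places containing the archimedean and the ramified ones. Consider the sections which are spherical outside $S$. On them, and up to a translation by a Weyl element, $M_c(s)$ is the product of $\otimes_{v\in S}J_c(\rho_v,\pi_v,s)$ and of the Gindikin--Karpelevich factor
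$$\frac{L^S(\rho\times\pi,s)}{L^S(\rho\times\pi,s+c)}\prod_{0\leq j<c}\frac{L^S(\rho,r_G,2s+2j)}{L^S(\rho,r_G,2s+2j+1)}\prod_{0\leq j<j'<c}\frac{L^S(\rho\times\rho,2s+j+j')}{L^S(\rho\times\rho,2s+j+j'+1)}.$$
In the two products, all the $L$-functions except $L^S(\rho,r_G,2s)$ are evaluated at points of real part at least $2$. There they converge absolutely \cite{JS}, and have order $0$. The local factors $L(\rho_v,r_G,2s)$ have order $0$ at $s_0$, because $|y_a|<1/2$. So the order of $M_c$ on these sections is
$$\ord_{s_0}\Lambda_c-\sum_{v\in S}\df_c(\rho_v,\pi_v,s_0).$$
This is at least $-1$ for every $S$, by Proposition \ref{simpleE}. The terms of the sum are nonnegative, by Proposition \ref{defect}. Hence almost all of them vanish, and
\begin{equation}\label{key}
\ord_{s_0}\Lambda_c=\ord_{s_0}M_c+\sum_v\df_c(\rho_v,\pi_v,s_0)\ \geq\ -1.
\end{equation}
It follows that $\Lambda_c$ has a pole if and only if $M_c$ has one and all the terms of the sum vanish.

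The image of the residue of $M_c$ is the restricted tensor product of the images of the local leading coefficients. At almost all places, $\Lang_c(\rho_v,\pi_v,s_0)$ is the spherical subquotient. Proposition \ref{defect} now gives the equivalence in (i). The last assertion of (i) follows from Lemma \ref{terms}.

For (ii), note that the $\pi_v$ are unitary, so their matrix coefficients are bounded. Their Langlands exponents are therefore dominated by the half-sum of the positive roots (\cite[IV.5, XI.3]{BW}). In particular $e(\pi_v)\leq(m^*-1)/2$. Consequently $L(\rho\times\pi,s)$ converges absolutely, and has order $0$, in $\re s>m^*/2+1$. This applies to $L(\rho\times\pi,s+c)$ at $s_0$.

For $0\leq i<c$, we have
$$\re(s_0+i)+\frac{c-i-1}2\ \geq\ \frac{m^*+1}2\ \geq\ e(\pi_v)+\frac12.$$
By Proposition \ref{long}, $\df_{c-i}(\rho_v,\pi_v,s_0+i)=0$ for all $v$. Formula \eqref{key}, applied to $c-i$ and $s_0+i$, gives
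$$\ord_{s_0+i}M_{c-i}=\ord_{s_0+i}\Lambda.$$
The case $i=0$ is the first assertion of (ii). The second follows from Lemma \ref{terms}, since $\Lambda$ is holomorphic at $s_0+i$ for $i\geq c$. \fin

For $c=1$, the residue of $E_1$ is square-integrable, and its constant term identifies it with the image of the residue of $M_1$. So ``subquotient'' in (i) may then be read as ``direct summand''. Under the hypotheses of \cite{M} this residue is irreducible, and we recover the equivalence of \cite[5.1]{M}.

\section{Order and number of poles}\label{number}

\begin{thm}\label{simple}
Let $\pi$ be cuspidal.

(i) All the poles of $L(\rho\times\pi,s)$ in $\mathbb C$ are simple.

(ii) The function $L(\rho\times\pi,s)$ is holomorphic on the line $\re s=1/2$. So is $L(\rho\times\pi,s)/L(\rho\times\pi,s+c)$ for every $c\geq1$.

(iii) If $\cS_\rho$ is empty, $L(\rho\times\pi,s)$ is entire. Otherwise its poles lie among the points $(1\pm b)/2$, with $1\leq b\leq\max\cS_\rho$ and $b\equiv\max\cS_\rho\pmod2$. If $s_0>1/2$ is a pole and $s_0+1$ is not, then $2s_0-1\in\cS_\rho$ and $2s_0+1\notin\cS_\rho$.
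\end{thm}

The function $L(\rho,r_G,2s)$ has no zero in $\re s\geq1/2$, by \cite{S3}. By Theorem \ref{eisenstein}, $\Lambda$ has at most simple poles in this half-plane. Hence so does $L(\rho\times\pi,s)$. Applying this to $\rho^\vee$ and using Proposition \ref{fe}, we obtain (i).

Suppose next that $L(\rho\times\pi,s)/L(\rho\times\pi,s+1)$ has a pole at $s_0$, with $\re s_0\geq1/2$. Then $\Lambda_1$ and $E_1$ have a pole at $s_0$. Let $\pi_+$ be an irreducible summand of the residue, which is square-integrable, and let $\cS^+$ be the set attached to it by (F1). At almost all places, $\pi_+^{\GL}$ has the Satake parameters of $\rho\nr^{s_0}\times\pi^{\GL}\times\rho^\vee\nr^{-s_0}$. By \cite{JS}, these two representations have the same cuspidal support. In view of the normalization of $\rho$, this forces $\rho\simeq\rho^\vee$ and $s_0\in\frac12\mathbb Z$.

Let $n(x)$ be the multiplicity of $\rho\nr^x$ in the cuspidal support of $\pi^{\GL}$. For $b\geq1$, the multiplicity of $(\rho,b)$ in $\cS$ is $n(\frac{b-1}2)-n(\frac{b+1}2)$, and it equals $0$ or $1$. In passing from $\pi$ to $\pi_+$, the number $n(s_0)$ increases by $1$, and the other $n(x)$ with $x\geq0$ do not change. We conclude that
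\begin{equation}\label{loc}
(\rho,2s_0+1)\in\cS^+,\qquad 2s_0+1\notin\cS_\rho,\qquad 2s_0-1\in\cS_\rho\ \text{ if }s_0\geq1.
\end{equation}
In particular, if $2s_0$ is odd, then $L(\rho,r_G,s)$ has a pole at $1$, by (F1).

We can now prove (ii). Suppose that $L(\rho\times\pi,s)/L(\rho\times\pi,s+c)$ has a pole at a point $s'$ with $\re s'=1/2$. Then $L(\rho\times\pi,s)/L(\rho\times\pi,s+1)$ has a pole at $s'+j$ for some $j\in[0,c-1]$. By the above, $s'=1/2$ and $L(\rho,r_G,2s)$ has a pole at $s'$. So $\Lambda_c$ has a multiple pole, which contradicts Theorem \ref{eisenstein}. Taking $c>m^*$ gives the assertion for $L(\rho\times\pi,s)$.

For (iii), let $s'$ be a pole with $\re s'>1/2$. Let $j\geq0$ be the least integer such that $s'+j+1$ is not a pole. Then $s_0=s'+j$ is a pole of $L(\rho\times\pi,s)/L(\rho\times\pi,s+1)$. So $s_0$ is a half-integer, $s_0\geq1$, and \eqref{loc} applies. All the elements of $\cS_\rho$ have the same parity, by (F1). This proves (iii) in $\re s>1/2$, and Proposition \ref{fe} gives the rest. \fin

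The theorem forces the multiple poles of $L(\rho\times\pi^{\GL},s)$ to be cancelled, either by local factors or by central zeros.

\begin{cor}
Let $\pi$ be cuspidal, with $\cS_\rho$ nonempty. Let $x\geq1$ be a half-integer such that $2x+1$ has the parity of the elements of $\cS_\rho$. Then
\begin{multline*}
\ord_{x}\frac{L(\rho\times\pi,s)}{L(\rho\times\pi^{\GL},s)}+\sum_{\substack{(\rho',b')\in\cS\\ b'\in2x+2\mathbb Z_{\geq0}}}\ord_{1/2}L(\rho\times\rho',s)\\
\geq\ \bigl|\{b\in\cS_\rho:b\geq2x-1\}\bigr|+\bigl|\{b\in\cS_\rho:b\geq2x+1\}\bigr|-1.
\end{multline*}
\end{cor}

The function $L(\rho\times\pi^{\GL},s)$ is the product of the $L(\rho\times\rho',s-j)$, where $(\rho',b')\in\cS$ and $j$ runs from $-(b'-1)/2$ to $(b'-1)/2$ in steps of $1$. At $s=x$, such a factor has a simple pole if $\rho'\simeq\rho$ and $x-j\in\{0,1\}$. It can vanish only if $x-j=1/2$. Count these factors and apply Theorem \ref{simple}(i). \fin

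\begin{rmq}
Cuspidality cannot be omitted from Theorem \ref{simple}, but the theorem yields a bound for every irreducible automorphic representation.
\end{rmq}

If $\pi$ is the trivial representation of $Sp(2n)$ and $\rho=1$, then $L(\rho\times\pi,s)$ is the product of the complete zeta functions $\zeta_k(s+j)$ for $|j|\leq n$, and it has double poles. In general, $\pi$ is a subquotient of $\rho_1\times\cdots\times\rho_t\rtimes\pi_0$, with $\pi_0$ and the $\rho_j$ cuspidal, the latter not necessarily unitary. The function $L(\rho\times\pi_0,s)$ has only simple poles. (If the space of $\pi_0$ has dimension at most $1$, this function is $1$ or $L(\rho,s)$.) Corollary \ref{monotone} therefore gives, for $\re s_0\geq1/2$,
$$\ord_{s_0}L(\rho\times\pi,s)\ \geq\ -1+\sum_{j=1}^t\ord_{s_0}L(\rho\times\rho_j,s)\,L(\rho\times\rho_j^\vee,s).$$

\end{document}
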